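\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\Xc}{\mathcal{X}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{\textsc{A Universal Lower Bound\\ for the Large Nodal Domains\\ of Monochromatic Random Waves}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The percolation model of Bogomolny and Schmit predicts that a monochromatic random wave on a closed surface has of order $r^{-2}$ nodal domains of diameter larger than $r$. We prove the lower bound in this prediction, in integrated form, for waves with a smooth spectral window on any closed surface. For $1<s<2$ and all scales $r$ above the correlation range, the sum of $\diam(D)^s$ over the nodal domains with $\diam(D)>r$ is at least $c\,r^{s-2}$ with high probability. The constant depends neither on the frequency nor on the window. In particular, the number of macroscopic nodal domains is unbounded.

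The proof uses no positive association. It rests on a parity identity for the Euler characteristic, valid for every sum of independent symmetric functions with small supports, and on a comparison between successive scales.

\smallskip
\noindent\textbf{Keywords and Phrases:} Random Waves, Nodal Domains, Bogomolny--Schmit Conjecture, Euler Characteristic, Percolation without FKG.

\smallskip
\noindent\textbf{AMS Classification:} 60G60, 60D05, 60K35, 58J50
\end{abstract}

\section{Introduction and main results}

\subsection{Monochromatic random waves}

Let $M$ be a closed connected smooth Riemannian surface. Let $\{\varphi_j\}$ be a real orthonormal basis of $L^2(M)$ with $\Delta\varphi_j+\lambda_j^2\varphi_j=0$ and $\lambda_j\ge0$. Fix a real Schwartz function $\psi(u)=\int\widehat\psi(t)e^{itu}\,dt$ that is not identically zero. Given a frequency $T$ and a width $\eta$, set
\begin{equation}\label{e:wave}
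m(\lambda):=\psi\Big(\frac{\lambda-T}{\eta}\Big)+\psi\Big(\frac{-\lambda-T}{\eta}\Big),
\qquad
f_{T,\eta}:=\sum_j m(\lambda_j)\,a_j\,\varphi_j ,
\end{equation}
where the $a_j$ are independent standard Gaussians. The second term in $m$ only serves to make $m$ even. If $\psi$ is compactly supported and $\eta/T$ is small, then $f_{T,\eta}$ is a finite combination of eigenfunctions with frequencies $T+O(\eta)$.

The wave is called \emph{monochromatic} when $\eta=o(T)$. If also $\eta\to\infty$, its scaling limit at the wavelength $1/T$ is the random plane wave, which is Berry's model for chaotic eigenfunctions \cite{Be,Ze}. On the square torus, $f_{T,\eta}$ is a weighted sum of independent arithmetic random waves. On the round sphere it is a weighted sum of independent random spherical harmonics.

\subsection{Nodal domains: number and size}

The \emph{nodal lines} of a function $u$ are the components of $u^{-1}(0)$, and its \emph{nodal domains} are the components of the complement.

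The total length of the nodal lines is the integral of a local quantity, and is well understood. For arithmetic random waves, Krishnapur, Kurlberg and Wigman \cite{KKW} found its variance. Marinucci, Peccati, Rossi and Wigman \cite{MPRW} found its limit law, which is not Gaussian and not universal.

The way the lines connect is not local, and here a universal answer is expected. Bogomolny and Schmit \cite{BS} proposed that the nodal domains of a monochromatic wave behave like the clusters of critical percolation. They predict that the fraction of domains with area above $A$ decays like $A^{-96/91}$, and that large domains have dimension $91/48$. Together these give the hyperscaling law
\begin{equation}\label{e:BS}
\#\{\text{nodal domains of diameter}>r\}\asymp r^{-2},\qquad 1/T\ll r\ll1 .
\end{equation}

Nazarov and Sodin \cite{NS1,NS2} proved that the total number of nodal domains is asymptotic to a multiple of $T^2$. The limiting distributions of their topology and area were obtained in \cite{SW,BW}. These theorems describe domains of size comparable to the wavelength, and do not reach the range in \eqref{e:BS}.

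Large domains are accessible when the covariance is nonnegative and decays quickly. The FKG inequality then leads to box-crossing estimates, as shown by Beffara and Gayet \cite{BG1} and, for the Kostlan ensemble, by Beliaev, Muirhead and Wigman \cite{BMW}. A perturbative extension for lattice models is in \cite{BG2}. The covariance of a monochromatic wave oscillates, so FKG fails. For such fields Muirhead, Rivera and Vanneuville \cite{MRV} proved that the percolation threshold is the zero level. Their method requires a small change of level, and leaves the nodal set itself open.

To our knowledge, no monochromatic ensemble was known to have an unbounded number of nodal domains of macroscopic diameter.

\subsection{Statement of the main results: the number of large nodal domains}

For $r>0$, let $\Nc(r)$ be the number of nodal domains $D$ of $f_{T,\eta}$ with $\diam D>r$, and let
\[
\Sc_s(r):=\sum_{D:\ \diam D>r}(\diam D)^s .
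\]
The law \eqref{e:BS} predicts $\Sc_s(r)\asymp r^{s-2}$ for $s<2$, and $\Sc_2(r)\asymp\log(1/r)$. We consider two kinds of window, each with its own \emph{range} $r_0$:
\begin{itemize}
\item[(A)] $\widehat\psi$ is supported in $[-1,1]$, and $r_0:=3/\eta$;
\item[(B)] $\psi$ is arbitrary, $\theta>0$ is fixed, and $r_0:=T^{\theta}/\eta$.
\end{itemize}
In case (A) the width $\eta$ may be a large constant, or may grow arbitrarily slowly. Case (B) includes all compactly supported smooth windows.

\begin{theorem}\label{t:waves}
Let $1<s<2$. There are $c,C,\kappa>0$ depending only on $M$ and $s$, and $\eta_0$ depending only on $M$, $\psi$ and $\theta$, with the following property. If $\eta_0\le\eta\le T/\eta_0$ and $r\ge r_0$, then
\begin{align}
\P\big(\Sc_s(r)\ge c\,r^{s-2}\big)&\ge1-Cr^{\kappa},\label{e:main1}\\
\P\big(\Nc(r)\le t/r\big)&\le C(t+r)\qquad\text{for all }t\ge0.\label{e:main2}
\end{align}
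\end{theorem}

The bound \eqref{e:main1} has the predicted order at every scale $r\ge r_0$. By \eqref{e:main2}, the number of domains of diameter larger than $r$ tends to infinity in probability as $r\to0$, uniformly in $T$ and $\eta$ with $r_0\le r$. We also obtain the predicted logarithm, and a constraint on any power law.

\begin{corollary}\label{c:log}
In the setting of Theorem \ref{t:waves}, let $r_0\le r\le1/2$. With probability at least $1-Cr^{\kappa/2}$ the following hold.
\begin{itemize}
\item[(a)] $\Sc_2(r)\ge c\log(1/r)$.
\item[(b)] If $\Nc(R)\le AR^{-\alpha}$ for all $R\ge r$, with $3/2<\alpha<2$, then $A\ge c_\alpha\, r^{\alpha-2}$.
\item[(c)] If $\Nc(R)\le AR^{-2}$ for all $R\ge r$, then $\Nc(r)\ge c_A\,r^{-2}$.
\end{itemize}
Here $c_\alpha>0$ depends only on $M$ and $\alpha$, and $c_A>0$ only on $M$ and $A$.
\end{corollary}

Thus no exponent smaller than $2$ is possible in \eqref{e:BS}. Above the range $r_0$, the upper bound in \eqref{e:BS} implies the lower bound.

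Theorem \ref{t:waves} follows from a general statement. Call $u\in C^\infty(M)$ \emph{regular} if $0$ is a regular value, so that its nodal lines are disjoint smooth closed curves. Let $N(u,r)$ be the number of nodal lines $\gamma$ with $\diam\gamma>r$, and let $S_s(u,r)$ be the sum of $(\diam\gamma)^s$ over these lines.

\begin{defn}\label{d:ls}
A random function $f$ is \emph{locally symmetric with range $r_0$} if it is almost surely regular and is a finite sum $f=\sum_if_i$ of independent smooth random functions, called \emph{pieces}, such that:
\begin{itemize}
\item $-f_i$ has the same law as $f_i$;
\item $f_i$ is supported in a deterministic set $K_i$ of diameter at most $r_0$.
\end{itemize}
\end{defn}

\begin{theorem}\label{t:general}
Let $1<s<2$. There are $c,C,\kappa>0$ depending only on $M$ and $s$ such that, for every locally symmetric $f$ with range $r_0$ and every $r\ge r_0$,
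\begin{align}
\P\big(S_s(f,r)\ge c\,r^{s-2}\big)&\ge1-Cr^{\kappa},\label{e:gen1}\\
\P\big(N(f,r)\le t/r\big)&\le C(t+r)\qquad\text{for all }t\ge0.\label{e:gen2}
\end{align}
\end{theorem}

The pieces need not be Gaussian, and they may oscillate arbitrarily fast. There is no assumption of stationarity, positive association or finite energy. For instance, the pieces may be arbitrary deterministic functions with small supports, multiplied by independent random signs, provided the sum is regular.

The order in \eqref{e:gen1} cannot be improved. Bump functions with random signs reproduce critical site percolation on a triangular lattice. There the box-crossing and BK inequalities give $\E N(f,r)\le Cr^{-2}$ (see \cite{Gr}).

\subsection{On the proofs of the main results}

Erase all nodal lines of diameter at most $r$, and let $Y_r$ be the Euler characteristic of the positive set that remains. This integer is bounded by the number of large lines, up to an additive constant. It is also the integral of a density that depends on the function only within distance $2r$.

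The main new ingredient is Lemma \ref{l:three}. Cut a disc of radius $100r$ into three sectors, and change the sign of the pieces in each sector separately. The alternating sum of the eight resulting values of $Y_r$ is \emph{always odd}. So every such disc makes $Y_r$ fluctuate, whatever the function looks like below the scale $r$. There are of order $r^{-2}$ well separated discs, which gives \eqref{e:gen2}.

For \eqref{e:gen1} we pass from a scale $R$ to the scale $LR$. The fluctuation created by one disc then grows by a factor of order $L$, unless it is cancelled by lines of diameter between $R$ and $LR$. If it is cancelled, there are many such lines. If it is not cancelled over a long range of scales, it forces many lines at a still larger scale.

Several ingredients have precedents. Nazarov and Sodin \cite{NS3} obtained fluctuations of the nodal count from independent local changes, in their case at saddle points. Playing bulk fluctuations against a geometric bound is the idea of the Imry--Ma argument, made rigorous in \cite{AW}. Three sectors appear in Kitaev's real-space formula for the Chern number \cite{Ki}. Parity arguments of other kinds produce macroscopic loops in \cite{CGHP,BGP}.

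\subsection{Plan of the paper}

In \S\ref{s:main} we define $Y_r$, state the auxiliary results and deduce the theorems. The probabilistic estimates are proved in \S\ref{s:prob}. In \S\ref{s:loc} we show that the waves \eqref{e:wave} fit Definition \ref{d:ls}, exactly or approximately. The parity lemma is proved in \S\ref{s:three}.

\section{Proofs of the main results}\label{s:main}

Unless stated otherwise, $c$ and $C$ denote positive constants depending only on $M$. Fix $\rho>0$ such that, for every $p\in M$, the exponential map at $p$ is a $1.01$-bi-Lipschitz diffeomorphism from the disc of radius $1000\rho$ onto $B(p,1000\rho)$.

We use two standard packing facts for $R\le\rho$. A maximal $R$-separated subset of $M$ has between $cR^{-2}$ and $CR^{-2}$ points. Every $R$-separated set is a union of at most $C$ sets that are $300R$-separated.

\subsection{The coarse Euler characteristic}

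Let $u$ be regular. A nodal line $\gamma$ with $\diam\gamma\le\rho$ bounds a closed disc $D(\gamma)$ in the ball of radius $2\rho$ about any of its points. Two such discs are nested or disjoint. The distance from a point has no local maximum within the injectivity radius, so its maximum over $D(\gamma)$ is attained on $\gamma$. Hence $\diam D(\gamma)=\diam\gamma$. Let $w(\gamma)\in\{\pm1\}$ be the sign of $u$ just inside $\gamma$.

For $r\le\rho$ and $u(x)\ne0$, define
\[
\sigma_r(u)(x):=\operatorname{sign}u(x)\cdot(-1)^{\#\{\gamma:\ \diam\gamma\le r,\ x\in D(\gamma)\}} .
\]
This function extends continuously across the nodal lines of diameter at most $r$, and changes sign across the others. Let $P_r(u)$ be the closure of $\{\sigma_r(u)=1\}$. It is a compact surface whose boundary consists of the nodal lines of diameter larger than $r$. Set
\[
Y_r(u):=\chi\big(P_r(u)\big).
\]
By the Gauss--Bonnet theorem, $Y_r(u)$ is the total mass of a signed measure $e_r(u)$. This measure is $1/2\pi$ times the sum of the Gaussian curvature on $P_r(u)$ and the geodesic curvature on $\partial P_r(u)$.

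\begin{lemma}\label{l:basic}
Let $u,v$ be regular and let $r\le R\le\rho$.
\begin{itemize}
\item[(a)] If $u=v$ on $B(x,2r)$, then $\sigma_r(u)=\sigma_r(v)$ and $e_r(u)=e_r(v)$ near $x$.
\item[(b)] $\sigma_r(-u)=-\sigma_r(u)$.
\item[(c)] $Y_r(u)-Y_R(u)=\sum_{\gamma:\ r<\diam\gamma\le R}w(\gamma)$.
\item[(d)] $|Y_r(u)|\le N(u,r)+C$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) A line of diameter at most $r$ whose disc meets $B(x,r/2)$ lies in $B(x,2r)$. So these lines are the same for $u$ and $v$.

(b) This is immediate from the definition.

(c) Erase the lines with $r<\diam\gamma\le R$ one at a time, inner lines first, reversing the colouring on $D(\gamma)$ when $\gamma$ is erased. When we reach $\gamma$, every line inside it has been erased and no line surrounding it has been. So the interior of $D(\gamma)$ has the constant colour $w(\gamma)$. The reversal deletes a disc component if $w(\gamma)=1$, and caps a boundary circle if $w(\gamma)=-1$. In both cases $\chi$ decreases by $w(\gamma)$.

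(d) A compact connected surface with nonempty boundary has $\chi\le1$. Hence $Y_r(u)$ and $Y_r(-u)$ are both at most $N(u,r)+2$. Their sum is $\chi(M)$.
\end{proof}

The next lemma is the key to the paper. It is proved in \S\ref{s:three}.

\begin{lemma}[Three sectors]\label{l:three}
Let $r\le\rho$ and $p\in M$. In normal coordinates at $p$, divide $B(p,100r)$ into three sectors $U_1,U_2,U_3$ of angle $120^\circ$. Let $h,g_1,g_2,g_3$ be smooth functions such that $h=0$ on $B(p,99r)$, and $g_i(x)=0$ whenever $d(x,U_i)>r$. Suppose that the eight functions
\[
u_\eps:=h+\eps_1g_1+\eps_2g_2+\eps_3g_3,\qquad\eps\in\{\pm1\}^3,
\]
are regular. Then $\sum_\eps\eps_1\eps_2\eps_3\,Y_r(u_\eps)$ is odd.
\end{lemma}

\subsection{Proof of Theorem \ref{t:general}}

Let $f$ be locally symmetric with range $r_0$. Choose a point in each set $K_i$, and say that $f_i$ is \emph{based} at that point. Take an independent copy $f'_i$ of each piece. For $U\subseteq M$, let $f^U$ be obtained from $f$ by replacing the pieces based in $U$ with their copies. It has the same law as $f$. For $r_0\le R\le\rho$, set
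\[
\delta_R(x):=Y_R(f)-Y_R\big(f^{B(x,100R)}\big).
\]
The following three propositions are proved in \S\ref{s:prob}.

\begin{proposition}\label{p:local}
For every $x$ and every $r_0\le R\le\rho$, we have $\P(\delta_R(x)\ne0)\ge1/8$.
\end{proposition}

\begin{proposition}\label{p:anti}
Let $r_0\le R\le\rho$ and $\tau>0$. Let $I\subset M$ be $300R$-separated, and suppose that $\sum_{x\in I}\P(|\delta_R(x)|\ge\tau)\ge\mu>0$. Then for all $t\ge0$,
\[
\P\big(|Y_R(f)|\le t\big)\le\frac{C(1+t/\tau)}{\sqrt\mu}.
\]
\end{proposition}

To compare scales, fix $r\ge r_0$ and an integer $L\ge2$. Put $R_k:=L^kr$, and let $\Xc_k$ be a maximal $R_k$-separated subset of $M$. For $y\in\Xc_{k+1}$, let $n_k(y)$ be the number of nodal lines of $f$ that have diameter in $(R_k,R_{k+1}]$ and meet the closed ball $\overline B(y,101R_{k+1})$. Define
\[
A_k:=\sum_{x\in\Xc_k}\E\min\big(|\delta_{R_k}(x)|,L^k\big),
\qquad
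V_k:=\sum_{y\in\Xc_{k+1}}\min\big(n_k(y),L^{k+1}\big).
\]

\begin{proposition}\label{p:step}
There is $c_1>0$, depending only on $M$ and not on $L$, such that whenever $R_{k+1}\le\rho$,
\[
A_{k+1}\ge\frac{c_1}{L}\,A_k-2\,\E V_k .
\]
Moreover $\Var V_k\le Cr^{-2}$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{t:general} assuming Propositions \ref{p:local}--\ref{p:step}]
By enlarging $C$, we may assume that $r$ is small in terms of $M$ and $s$.

Take a $300r$-separated set with at least $cr^{-2}$ points. The variables $\delta_r(x)$ are integers, so Proposition \ref{p:local} lets us apply Proposition \ref{p:anti} with $\tau=1$ and $\mu=cr^{-2}$. By Lemma \ref{l:basic}(d),
\[
\P\big(N(f,r)\le t/r\big)\le\P\big(|Y_r(f)|\le t/r+C\big)\le C(t+r).
\]
This is \eqref{e:gen2}.

For \eqref{e:gen1}, put $\beta:=(s-1)/4$ and fix $L\ge2$ with $L^{\beta}\ge1/c_1$. In the rest of this proof, constants may depend on $s$. Since $1+\beta<s-3\beta/2$, we can fix $a\in(0,1)$ with
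\begin{equation}\label{e:a}
a(1+\beta)<1<a(s-3\beta/2).
\end{equation}
Let $K$ be the largest integer with $\Lambda:=L^K\le r^{-a}$. Then $\Lambda\asymp r^{-a}$, and $R_K=r\Lambda\le\rho$ for small $r$.

Proposition \ref{p:local} gives $A_0\ge cr^{-2}$. Proposition \ref{p:step} gives $A_k\le L^{1+\beta}(A_{k+1}+2\E V_k)$. Iterating,
\begin{equation}\label{e:dich}
cr^{-2}\le\Lambda^{1+\beta}A_K+2\,\E V,
\qquad\text{where}\quad V:=\sum_{k<K}L^{(1+\beta)(k+1)}V_k .
\end{equation}
At least one of the two terms on the right is therefore of order $r^{-2}$ or larger.

\smallskip
\emph{Case 1: $\E V\ge cr^{-2}$.} By Proposition \ref{p:step} and the triangle inequality in $L^2$, the standard deviation of $V$ is at most $Cr^{-1}\Lambda^{1+\beta}$. Chebyshev's inequality gives
\[
\P(V<\E V/2)\le C\big(r\Lambda^{1+\beta}\big)^2 .
\]
By \eqref{e:a}, this is $O(r^\kappa)$ for some $\kappa>0$.

A line with diameter in $(R_k,R_{k+1}]$ is counted in $n_k(y)$ for at most $C$ points $y\in\Xc_{k+1}$. For such a line, $L^{(1+\beta)(k+1)}\le L^2(\diam\gamma/r)^s$. Hence $V\le Cr^{-s}S_s(f,r)$, and \eqref{e:gen1} follows.

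\smallskip
\emph{Case 2: $A_K\ge cr^{-2}\Lambda^{-1-\beta}$.} Write $R:=R_K$. There is a $300R$-separated set $I\subseteq\Xc_K$ with
\[
\sum_{x\in I}\E\min(|\delta_R(x)|,\Lambda)\ge cr^{-2}\Lambda^{-1-\beta},
\qquad |I|\le Cr^{-2}\Lambda^{-2}.
\]
Each summand is at most $\tau+\Lambda\,\P(|\delta_R(x)|\ge\tau)$. Take $\tau:=c'\Lambda^{1-\beta}$, with $c'$ so small that $\tau|I|$ is at most half of the lower bound above. Then
\[
\sum_{x\in I}\P(|\delta_R(x)|\ge\tau)\ge\mu:=cr^{-2}\Lambda^{-2-\beta}.
\]
Put $t:=r^{-2}\Lambda^{-s}$, which is at least $1$. Lemma \ref{l:basic}(d) and Proposition \ref{p:anti} give
\[
\P\big(N(f,R)\le t\big)\le\frac{C}{\sqrt\mu}+\frac{Ct}{\tau\sqrt\mu}
\le Cr\Lambda^{1+\beta/2}+Cr^{-1}\Lambda^{-s+3\beta/2}.
\]
By \eqref{e:a}, this is $O(r^\kappa)$ for some $\kappa>0$. On the complementary event, $S_s(f,r)\ge tR^s=r^{s-2}$.
\end{proof}

\subsection{Proof of Theorem \ref{t:waves} and Corollary \ref{c:log}}

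The next proposition is proved in \S\ref{s:loc}.

\begin{proposition}\label{p:loc}
Let $\eta_0\le\eta\le T/\eta_0$, with $\eta_0$ large in terms of $M$, $\psi$ and $\theta$. Then $f_{T,\eta}$ is almost surely regular, and there is a locally symmetric function $f$ with range $r_0$, on the same probability space, such that:
\begin{itemize}
\item in case {\rm(A)}, $f=f_{T,\eta}$;
\item in case {\rm(B)}, with probability at least $1-1/T$ there is a bijection between the nodal lines of $f$ and of $f_{T,\eta}$ that changes diameters by at most $1/T$.
\end{itemize}
\end{proposition}

\begin{proof}[Proof of Theorem \ref{t:waves} assuming Proposition \ref{p:loc}]
Again we may assume that $r$ is small. Note that $r\ge r_0\ge1/T$. Outside an event of probability $1/T\le r$, a line of $f$ with diameter $d>2r$ therefore corresponds to a line of $f_{T,\eta}$ with diameter at least $d/2>r$. Applying Theorem \ref{t:general} to $f$ at the scale $2r$, we obtain \eqref{e:gen1} and \eqref{e:gen2} for $f_{T,\eta}$.

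It remains to pass from lines to domains. Form the graph whose vertices are the nodal domains and whose edges are the nodal lines. It is connected. It is also a retract of $M$ up to homotopy, so its first Betti number is at most $b:=b_1(M)$.

Choose a rooted spanning tree, and send each of its edges to the endpoint farther from the root. This maps all but at most $b$ nodal lines injectively to adjacent nodal domains. A domain has diameter at least that of any line in its boundary. Thus
\[
\Nc(r)\ge N(f_{T,\eta},r)-b,\qquad\Sc_s(r)\ge S_s(f_{T,\eta},r)-b\,(\diam M)^s .
\]
For small $r$ these losses are absorbed in the constants.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:log}]
Apply \eqref{e:main1} with $s=3/2$ at each scale $R=2^kr\le\sqrt r$, $k\ge0$. By a union bound, with probability at least $1-Cr^{\kappa/2}$ we have $R^{1/2}\Sc_{3/2}(R)\ge c$ at all these scales.

Sum this inequality over the scales, of which there are at least $c\log(1/r)$. A domain $D$ contributes at most $C(\diam D)^2$ to the sum. This gives (a).

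For (b) and (c), suppose that $\Nc(R)\le AR^{-\alpha}$ for all $R\ge r$, where $3/2<\alpha\le2$. Integration by parts gives $\Sc_{3/2}(R)\le C_\alpha AR^{3/2-\alpha}$ for $R\ge r$. Taking $R=r$ proves (b).

If $\alpha=2$, choose $H\ge1$, depending only on $M$ and $A$, so that $\Sc_{3/2}(Hr)\le\frac12cr^{-1/2}$. The domains with diameter in $(r,Hr]$ then contribute at least $\frac12cr^{-1/2}$ to $\Sc_{3/2}(r)$. Each contributes at most $(Hr)^{3/2}$, which gives (c).
\end{proof}

\begin{remark}[On what is not proved]
The results fall short of the Bogomolny--Schmit conjecture in three ways.

First, the sharp order is obtained for the sums $\Sc_s(r)$. For the plain count $\Nc(r)$ at a prescribed scale, our unconditional bound has order $r^{-1}$ rather than $r^{-2}$.

Second, we measure diameters and prove only lower bounds. We do not obtain box-crossing estimates, and we do not exclude that the large domains are thin.

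Third, the window must be smooth and $r$ must exceed $r_0$. Single eigenspaces are not covered, because an eigenfunction cannot have small support. Sharp spectral windows are not covered either, because their kernels decay too slowly for the approximation in \S\ref{s:loc}.
\end{remark}

\section{Proofs of Propositions \ref{p:local}, \ref{p:anti} and \ref{p:step}}\label{s:prob}

\subsection{Preliminary results}

\begin{lemma}\label{l:add}
Let $r_0\le R\le\rho$, and let $I\subset M$ be $300R$-separated. The variables $\delta_R(x)$, $x\in I$, are independent and symmetric. Moreover, for every $J\subseteq I$,
\begin{equation}\label{e:add}
Y_R(f)-Y_R\big(f^{U(J)}\big)=\sum_{x\in J}\delta_R(x),
\qquad\text{where } U(J):=\bigcup_{x\in J}B(x,100R).
\end{equation}
\end{lemma}

\begin{proof}
The functions $f$ and $f^{B(x,100R)}$ agree outside $\overline B(x,101R)$. By Lemma \ref{l:basic}(a), their measures $e_R$ agree outside $B(x,104R)$. On that ball the two measures depend only on the pieces and copies based in $B(x,110R)$.

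For $x\in I$, the balls $B(x,110R)$ are disjoint. This gives both the independence and \eqref{e:add}. Finally, exchanging the pieces based in $B(x,100R)$ with their copies preserves the joint law and changes the sign of $\delta_R(x)$.
\end{proof}

We use two classical facts about sums with independent uniform signs $\xi_i\in\{\pm1\}$.
\begin{itemize}
\item The Erd\H os--Littlewood--Offord inequality \cite{Er}: if at least $Z$ of the numbers $d_i$ satisfy $|d_i|\ge\tau$, then $\sum\xi_id_i$ lies in a given interval of length $t$ with probability at most $C(1+t/\tau)/\sqrt Z$.
\item The Paley--Zygmund inequality, combined with $\E(\sum\xi_id_i)^4\le3(\sum d_i^2)^2$, gives
\begin{equation}\label{e:PZ}
\P\Big(\Big|\sum\xi_id_i\Big|\ge\tfrac12\Big(\sum d_i^2\Big)^{1/2}\Big)\ge\tfrac3{16}.
\end{equation}
\end{itemize}

\subsection{Proof of Proposition \ref{p:local}: every disc creates a fluctuation}

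Divide $B(x,100R)$ into three sectors as in Lemma \ref{l:three}, with $R$ in place of $r$. Let $g_i$ be the sum of the pieces based in $U_i$, and let $h$ be the sum of the other pieces. Since $r_0\le R$, the support conditions of the lemma hold.

Condition on the pieces that form $h$. By independence and symmetry, each $u_\eps$ has the same conditional law as $f$. In particular, all eight are almost surely regular.

The alternating sum of the eight integers $Y_R(u_\eps)$ is odd, so they are not all equal. Hence any given value is taken by at most seven of them. It follows that the conditional law of $Y_R(f)$ has no atom of mass larger than $7/8$.

The variables $Y_R(f)$ and $Y_R(f^{B(x,100R)})$ are conditionally independent with this law. So they coincide with probability at most $7/8$. \qed

\subsection{Proof of Proposition \ref{p:anti}: anti-concentration}

We may assume that $\mu\ge1$. Let $Z$ be the number of $x\in I$ with $|\delta_R(x)|\ge\tau$. By Lemma \ref{l:add}, $Z$ is a sum of independent indicators. So $\Var Z\le\E Z$, and $\P(Z<\mu/2)\le4/\mu$.

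Let $J$ be a uniformly random subset of $I$, independent of everything else. Then $f^{U(J)}$ has the same law as $f$. Condition on all the pieces and their copies. By \eqref{e:add}, $Y_R(f^{U(J)})$ is a constant plus $\frac12\sum_{x\in I}\xi_x\delta_R(x)$, where the $\xi_x$ are independent uniform signs. On the event $Z\ge\mu/2$, the Erd\H os--Littlewood--Offord inequality gives the required bound. \qed

\subsection{Proof of Proposition \ref{p:step}: from one scale to the next}

Write $R:=R_k$ and $R':=R_{k+1}=LR$. On $\R$ consider the metric
\[
\langle v,v'\rangle:=\min(|v-v'|,L^{k+1}).
\]
Fix $y\in\Xc_{k+1}$. Call $x\in\Xc_k$ a \emph{child} of $y$ if $d(x,y)\le R'$, and set
\[
A(y):=\sum_{x\text{ child of }y}\E\min(|\delta_R(x)|,L^k).
\]
There are at most $CL^2$ children. We can choose a $300R$-separated set $I$ of children whose terms add up to at least $cA(y)$. Note that $U(I)\subseteq B(y,100R')$.

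\smallskip
\emph{Step 1: the fluctuations of the children add up.} Let
\[
W:=|I|^{-1/2}\sum_{x\in I}\min(|\delta_R(x)|,L^k).
\]
By the Cauchy--Schwarz inequality, $W\le(\sum_{x\in I}\delta_R(x)^2)^{1/2}$. Also $W\le|I|^{1/2}L^k\le CL^{k+1}$.

By Lemma \ref{l:add}, the difference $Y_R(f)-Y_R(f^{U(I)})$ has the law of $\sum_{x\in I}\xi_x|\delta_R(x)|$, with independent uniform signs $\xi_x$. So \eqref{e:PZ} gives
\begin{equation}\label{e:s1}
\E\big\langle Y_R(f),Y_R(f^{U(I)})\big\rangle
\ge\tfrac3{16}\,\E\min(W/2,L^{k+1})\ge c\,\E W\ge\frac cL\,A(y).
\end{equation}

\emph{Step 2: resampling the whole ball.} Let $F$ be obtained from $f$ by resampling all the pieces based in $B(y,100R')$, using a new independent set of copies. The pairs $(f,F)$ and $(f^{U(I)},F)$ have the same law. By the triangle inequality,
\begin{equation}\label{e:s2}
\E\big\langle Y_R(f),Y_R(f^{U(I)})\big\rangle\le2\,\E\big\langle Y_R(f),Y_R(F)\big\rangle .
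\end{equation}

\emph{Step 3: erasing the lines of intermediate size.} The functions $f$ and $F$ agree outside $\overline B(y,101R')$. So they have the same nodal lines disjoint from this ball, with the same weights $w$. By Lemma \ref{l:basic}(c), the differences
\[
Y_R(f)-Y_R(F)\qquad\text{and}\qquad Y_{R'}(f)-Y_{R'}(F)
\]
differ by at most the sum of the values of $n_k(y)$ for $f$ and for $F$. These two values have the same law. Therefore
\begin{equation}\label{e:s3}
\E\big\langle Y_{R'}(f),Y_{R'}(F)\big\rangle
\ge\E\big\langle Y_R(f),Y_R(F)\big\rangle-2\,\E\min(n_k(y),L^{k+1}).
\end{equation}

The left side of \eqref{e:s3} equals $\E\min(|\delta_{R'}(y)|,L^{k+1})$. Combine \eqref{e:s1}--\eqref{e:s3} and sum over $y\in\Xc_{k+1}$. Every point of $\Xc_k$ is a child of some $y$, so we obtain the first assertion. None of the constants above depends on $L$.

\smallskip
\emph{Step 4: the variance.} The number $n_k(y)$ depends only on the pieces based in $B(y,110R')$. So $V_k$ is a sum of at most $C(R')^{-2}$ terms, each bounded by $L^{k+1}$ and each independent of all but at most $C$ of the others. Hence
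\[
\Var V_k\le C(R')^{-2}L^{2(k+1)}=Cr^{-2}. \tag*{\qed}
\]

\section{Proof of Proposition \ref{p:loc}: localising the waves}\label{s:loc}

\subsection{Auxiliary results}

We use two standard facts from spectral theory.

The first is finite propagation speed (see e.g.\ \cite{So}). The kernel of $\cos(t\sqrt{-\Delta})$ is supported in $\{d(x,y)\le|t|\}$.

The second is the local Weyl law with derivatives \cite{Xu}. For $\lambda\ge1$, and uniformly in $x\in M$, $z\in\R$ and $v\in T_xM$,
\begin{equation}\label{e:weyl}
\sum_{\lambda_j\le\lambda}\big(z\varphi_j(x)+\partial_v\varphi_j(x)\big)^2
=\frac{z^2\lambda^2}{4\pi}+\frac{|v|^2\lambda^4}{16\pi}+O\big(z^2\lambda+|v|^2\lambda^3\big).
\end{equation}

\begin{lemma}\label{l:reg}
Let $g$ be a smooth centred Gaussian function on $M$. Suppose that at every point the covariance matrix of $(g,\nabla g)$ is at least the identity. Then for $0<\tau\le1\le H$,
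\[
\P\Big(\|g\|_{C^2}\le H\ \text{ and }\ \min_M(|g|+|\nabla g|)\le\tau\Big)\le C\tau H^2 .
\]
In particular, $g$ is almost surely regular.
\end{lemma}

\begin{proof}
On this event, the set $\{|g|+|\nabla g|\le C\tau\}$ contains a ball of radius $\tau/H$. The density of $(g(x),\nabla g(x))$ is at most $1$, so the expected area of that set is at most $C\tau^3$. Markov's inequality gives the bound. Letting $\tau\to0$ and then $H\to\infty$ gives regularity.
\end{proof}

The lemma applies to $f_{T,\eta}$. Indeed, there are $c_\psi>0$ and an interval $[u_0,u_1]$ on which $|\psi|\ge3c_\psi$. If $\eta_0$ is large, the interval $T+\eta[u_0,u_1]$ lies in $[T/2,2T]$, and $|m|\ge2c_\psi$ on it. Subtracting the values of \eqref{e:weyl} at its endpoints gives
\begin{equation}\label{e:nondeg}
\Var\big(zf_{T,\eta}(x)+\partial_vf_{T,\eta}(x)\big)
\ge c_\psi^2\,\big(c\,\eta\,(u_1-u_0)-C\big)\big(z^2T+|v|^2T^3\big)\ge z^2+|v|^2,
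\end{equation}
provided $\eta_0$ is large. The same argument applies to any multiplier within $c_\psi$ of $m$.

\subsection{Case (A): finite range}

Suppose that $\widehat\psi$ is supported in $[-\ell,\ell]$. From \eqref{e:wave},
\[
m(\lambda)=2\eta\int\widehat\psi(\eta t)\,e^{-itT}\cos(t\lambda)\,dt .
\]
So the smooth kernel $k(x,y):=\sum_jm(\lambda_j)\varphi_j(x)\varphi_j(y)$ vanishes for $d(x,y)>\ell/\eta$.

Let $\mathcal W$ be a white noise on $M$ with $a_j=\mathcal W(\varphi_j)$. Partition $M$ into finitely many Borel sets $E_i$ of diameter at most $\ell/\eta$. Then
\[
f_{T,\eta}=\sum_if_i,\qquad f_i(x):=\int_{E_i}k(x,y)\,\mathcal W(dy).
\]
The $f_i$ are smooth, independent and symmetric. Each is supported in a deterministic set of diameter at most $3\ell/\eta$. By \eqref{e:nondeg} and Lemma \ref{l:reg}, $f_{T,\eta}$ is locally symmetric with range $3\ell/\eta$. Taking $\ell=1$ proves case (A).

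\subsection{Case (B): approximation}

Fix a real even function $\omega\in C_c^\infty(-1,1)$ that equals $1$ near $0$. Define a real function $\psi_0$ by
\[
\widehat{\psi_0}(t):=\widehat\psi(t)\,\omega(3t/T^\theta).
\]
Let $f$ be the wave \eqref{e:wave} built from $\psi_0$, with the same coefficients $a_j$.

Every Schwartz seminorm of $\psi-\psi_0$ is $O(T^{-A})$, for every $A$. In particular \eqref{e:nondeg} also holds for $f$. By the argument of case (A) with $\ell=T^\theta/3$, the function $f$ is locally symmetric with range $T^\theta/\eta$.

Write $g:=f_{T,\eta}$. The Sobolev embedding $H^4\subset C^2$ and Weyl's law give
\[
\E\|g\|_{C^2}^2=O(T^{10}),\qquad\E\|f-g\|_{C^2}^2=O(T^{-40}),
\]
with implied constants depending on $M$, $\psi$ and $\theta$. Apply Markov's inequality, and Lemma \ref{l:reg} with $H=T^6$ and $\tau=T^{-14}$. With probability $1-O(T^{-2})$ we get
\begin{equation}\label{e:stable}
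\min_M(|g|+|\nabla g|)>T^{-14}\qquad\text{and}\qquad\|f-g\|_{C^1}\le T^{-17}.
\end{equation}
This probability is at least $1-1/T$ when $\eta_0$ is large, since $T\ge\eta_0^2$.

On the event \eqref{e:stable}, let $g_t:=g+t(f-g)$ for $0\le t\le1$. At each zero of $g_t$ we have $|\nabla g_t|\ge T^{-14}/2$. So the zero sets of $g_t$ form a smooth isotopy, driven by the vector field
\[
-(f-g)\,\frac{\nabla g_t}{|\nabla g_t|^2}.
\]
Its speed on the zero sets is at most $2T^{-3}$. The isotopy matches the nodal lines of $g$ with those of $f$, and changes diameters by at most $4T^{-3}\le1/T$. \qed

\section{Proof of Lemma \ref{l:three}: the parity identity}\label{s:three}

Write $\sigma_\eps:=\sigma_r(u_\eps)$ and $P_\eps:=P_r(u_\eps)$. By Sard's theorem, we can choose a closed ball $Q$ centred at $p$, with radius between $50r$ and $51r$, whose boundary is transverse to the nodal sets of all eight functions.

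Say that $\eps_i$ is \emph{inactive} at $x$ if $d(x,U_i)>3r$. In that case $g_i=0$ on $B(x,2r)$. By Lemma \ref{l:basic}(a), $\sigma_\eps$ and $P_\eps$ then do not depend on $\eps_i$ near $x$.

For each $i$, choose $q_i\in\partial Q$ within $10^\circ$ of the bisector of $U_i$ and on none of the eight nodal sets. Elementary geometry in normal coordinates shows the following.
\begin{itemize}
\item[(i)] At every point outside the interior of $Q$, at least one sign is inactive.
\item[(ii)] Let $\{i,j,l\}=\{1,2,3\}$. On the shorter closed arc of $\partial Q$ from $q_i$ to $q_j$, the sign $\eps_l$ is inactive. In particular, at $q_i$ both signs other than $\eps_i$ are inactive.
\end{itemize}
Indeed, in each case the point is at distance at least $50r$ from $p$. It either lies outside $B(p,200r)$, or makes an angle of at least $50^\circ$ with the sector concerned.

\subsection{Reduction to the disc $Q$}

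Apply the Gauss--Bonnet theorem to $P_\eps\cap Q$, which is a surface with corners. We get
\[
\chi(P_\eps\cap Q)=e_r(u_\eps)(Q)+\nu_\eps(\partial Q).
\]
Here $\nu_\eps$ is the signed measure on $\partial Q$ formed by the geodesic curvature of $\partial Q\cap P_\eps$ and the exterior angles at the corners, divided by $2\pi$. Therefore
\[
Y_r(u_\eps)=\chi(P_\eps\cap Q)-\nu_\eps(\partial Q)+e_r(u_\eps)(M\setminus Q).
\]

Both $\nu_\eps$ and $e_r(u_\eps)$ are determined locally by $P_\eps$. By (i), near any point outside the interior of $Q$ they do not depend on one of the three signs. So their alternating sums over $\eps$ vanish there. Thus
\begin{equation}\label{e:red}
\sum_\eps\eps_1\eps_2\eps_3\,Y_r(u_\eps)=\sum_\eps\eps_1\eps_2\eps_3\,\chi(P_\eps\cap Q)
\equiv\sum_\eps\chi(P_\eps\cap Q)\pmod2 .
\end{equation}

\subsection{Reduction to the circle $\partial Q$}

Since $h=0$ on $B(p,99r)$, we have $u_{-\eps}=-u_\eps$ on that ball. By Lemma \ref{l:basic}(a) and (b),
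\begin{equation}\label{e:odd}
\sigma_{-\eps}=-\sigma_\eps\quad\text{on a neighbourhood of }Q .
\end{equation}
Let $z_\eps$ be the number of sign changes of $\sigma_\eps$ along $\partial Q$.

By \eqref{e:odd}, the sets $P_\eps\cap Q$ and $P_{-\eps}\cap Q$ cover $Q$. Their intersection consists of $z_\eps/2$ arcs and some closed curves. Hence
\[
\chi(P_\eps\cap Q)+\chi(P_{-\eps}\cap Q)=1+z_\eps/2 .
\]
There are four pairs $\pm\eps$, and each has one representative with $\eps_1=1$. So the right side of \eqref{e:red} is congruent modulo $2$ to
\begin{equation}\label{e:half}
\frac12\sum_{\eps:\ \eps_1=1}z_\eps .
\end{equation}

\subsection{Counting on the three arcs}

Consider the arc from $q_1$ to $q_2$. By (ii), $\sigma_\eps$ does not depend on $\eps_3$ there. Let $z'$ and $z''$ be the numbers of sign changes on this arc of $\sigma_{(+,+,+)}$ and of $\sigma_{(+,-,+)}$. The arc contributes $z'+z''$ to \eqref{e:half}.

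At $q_1$, the value of $\sigma_\eps$ depends only on $\eps_1$. So
\[
\sigma_{(+,-,+)}(q_1)=\sigma_{(+,+,+)}(q_1).
\]
At $q_2$, it depends only on $\eps_2$. Using \eqref{e:odd},
\[
\sigma_{(+,-,+)}(q_2)=\sigma_{(-,-,-)}(q_2)=-\sigma_{(+,+,+)}(q_2).
\]
The product of the two functions thus equals $1$ at $q_1$ and $-1$ at $q_2$. It follows that $z'+z''$ is odd.

By \eqref{e:odd}, the contribution of an arc to \eqref{e:half} does not depend on which representative of each pair $\pm\eps$ is used. The same argument therefore applies to the other two arcs, with the indices permuted. So \eqref{e:half} is a sum of three odd numbers, and is odd. \qed

\end{document}
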